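\documentclass[12pt,a4paper,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Err}{Err}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title{A negative pinching theorem for three-dimensional Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that rescaled Ricci flow on a complete $3$-manifold whose sectional curvatures are sufficiently close to $-1$ exists for all time and keeps the curvatures close to $-1$. If the volume is finite, then the flow converges to a complete hyperbolic metric. The pinching constant is universal: it does not depend on the volume, the diameter or the injectivity radius. The proof rests on a monotonicity formula for the second fundamental form of horospheres.

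We also show that there is no such estimate in any dimension $n \geq 4$, and that for $n \geq 8$ an arbitrarily well pinched complete metric on $\IR^n$ can become singular in finite time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}
Our main result is the following counterpart in negative curvature to the convergence theorems for positively pinched metrics.

\begin{Theorem} \label{Thm:main}
There are universal constants $\varepsilon_0 > 0$ and $C_0 < \infty$ with the following property.
Let $(M, g_0)$ be a complete connected Riemannian $3$-manifold whose sectional curvatures satisfy
\[ |{\sec_{g_0}} + 1| \leq \varepsilon \leq \varepsilon_0. \]
Then the rescaled Ricci flow $\dot g_t = -2 \Ric_{g_t} - 4 g_t$ with initial metric $g_0$ is defined for all $t \geq 0$, and
\[ |{\sec_{g_t}} + 1| \leq C_0 \varepsilon \qquad \text{for all } t \geq 0. \]
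If $g_0$ has finite volume, or more generally if $\Ric_{g_0} + 2 g_0 \in L^2$, then $g_t$ converges to a complete hyperbolic metric on $M$. The convergence is smooth and exponentially fast on compact subsets, and no diffeomorphisms are needed.
\end{Theorem}

Hamilton \cite{Ham} proved that Ricci flow takes a closed $3$-manifold of positive Ricci curvature to a space form.
For negative curvature, convergence theorems were obtained by Min-Oo \cite{MO} and Ye \cite{Ye}, but their pinching constants depend on further data such as the diameter or the volume.
The problem behind Ye's work, as recorded in \cite{FO}, is whether a constant depending only on the dimension suffices.
Theorem \ref{Thm:main} solves this problem in dimension $3$.
Farrell and Ontaneda \cite{FO} showed that for $n > 10$ there are arbitrarily well pinched closed manifolds on which the flow does not converge to a negatively curved Einstein metric.

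There are three other groups of related results.
The first consists of stability theorems, in which $g_0$ is assumed to be close to a given hyperbolic metric.
For $\IH^n$ see \cite{SSS}, \cite{BamSym}. For manifolds of finite volume see Bamler \cite{Bam}, which was the starting point of this paper.
Secondly, Hamenst\"adt and J\"ackel \cite{HJ}, extending unpublished work of Tian, perturb pinched metrics to Einstein metrics by elliptic methods. They need no volume bound, but they assume that a weighted $L^2$-norm of $\Ric + (n-1) g$ is small.
Finally, Perelman's work \cite{Per1}, \cite{Per2} shows that a closed negatively curved $3$-manifold is hyperbolic, and that Ricci flow \emph{with surgery} eventually finds the hyperbolic metric (see \cite[Theorem 1.4]{BamLT}).
This does not exclude singularities, and it gives no pinching at intermediate times.
We will use neither surgery nor geometrization.

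The metrics in Theorem \ref{Thm:main} can be far from every hyperbolic metric. Consider
\begin{equation} \label{eq:soliton}
 ds^2 + e^{2as} dx_1^2 + e^{2bs} dx_2^2, \qquad a^2 + b^2 = 2,
\end{equation}
with $a \neq b$ close to $1$.
A manifold with a cusp of this shape is not bilipschitz equivalent to a hyperbolic one.
On $\IR^3$, the metrics (\ref{eq:soliton}) are homogeneous expanding solitons (see \cite{Lau}): the rescaled flow only changes them by scaling $x_1$ and $x_2$.
So in general the pinching does not improve, and the convergence statement needs some additional hypothesis.

Here are two consequences.
For a closed manifold $M$, let $\Met_\varepsilon(M)$ be the space of metrics with $|{\sec} + 1| \leq \varepsilon$, equipped with the smooth topology.

\begin{Corollary} \label{Cor:main}
\begin{enumerate}[(a)]
\item If $M$ is a closed hyperbolic $3$-manifold and $\varepsilon \leq \varepsilon_0$, then the inclusion $\Met_\varepsilon(M) \to \Met_{C_0 \varepsilon}(M)$ is null-homotopic.
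\item There is a universal $\varepsilon_1 > 0$ such that for every complete hyperbolic $3$-manifold $(M, \ov g)$ of finite volume, every smooth metric $g_0$ with $|g_0 - \ov g|_{\ov g} \leq \varepsilon_1$ is the initial metric of a rescaled Ricci flow which converges to a metric isometric to $\ov g$.
\end{enumerate}
\end{Corollary}

In \cite[Theorem 1.1]{Bam}, the constant in (b) depends on the diameter of the compact part of $M$.

Our second theorem shows that the curvature estimate of Theorem \ref{Thm:main} is special to dimension $3$. In higher dimensions, pinching of the initial metric gives no upper curvature bound at all.

\begin{Theorem} \label{Thm:high}
Let $n \geq 4$ and $\varepsilon > 0$.
\begin{enumerate}[(a)]
\item For every $\Lambda < \infty$, every closed hyperbolic $n$-manifold has a finite cover with a metric $g_0$ such that $|{\sec_{g_0}} + 1| \leq \varepsilon$, and such that the rescaled Ricci flow starting from $g_0$ has a sectional curvature larger than $\Lambda$ at some time.
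\item If $n \geq 8$, then there is a complete metric $g_0$ on $\IR^n$ with $|{\sec_{g_0}} + 1| \leq \varepsilon$ whose curvature blows up in finite time under Ricci flow.
\end{enumerate}
\end{Theorem}

We do not know whether (b) holds on closed manifolds, or for $4 \leq n \leq 7$.
Also, since one step of the proof of Theorem \ref{Thm:main} is a compactness argument, we do not obtain a value for $\varepsilon_0$.

Section \ref{sec:Prelim} collects standard facts and section \ref{sec:Outline} explains the strategy.
In section \ref{sec:horo} we compute how horospheres evolve, and in section \ref{sec:mono} we derive the monotonicity formula.
Theorem \ref{Thm:main} and Corollary \ref{Cor:main} are proved in section \ref{sec:final}.
Section \ref{sec:high} contains the proof of Theorem \ref{Thm:high} and only depends on section \ref{sec:Prelim}.

\section{Preliminaries} \label{sec:Prelim}
\subsection{Rescaled Ricci flow}
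By a \emph{flow} we mean a solution to
\[ \dot g_t = -2 E_t, \qquad E = \Ric + (n-1) g, \]
with complete time slices and with bounded curvature on compact time intervals.
Every complete metric of bounded curvature is the initial metric of a unique maximal flow, and if this flow exists only for a finite time, then its curvature is unbounded (\cite{Shi}, \cite{CZ}).
By uniqueness, isometries of $g_0$ are isometries of every $g_t$.
The maximum principle holds on flows for subsolutions which are bounded from above on compact time intervals.

We identify vectors and covectors using $g_t$.
Let $\nabla_t$ be the time derivative of tensors which is compatible with the metric; on $1$-forms $\nabla_t \alpha = \partial_t \alpha + E(\alpha)$.
Set $\Box = \nabla_t - \triangle$.
We write $\DIV = \tr \nabla$, denote the scalar curvature by $R$, and let $\Rm(h)_{ij} = R_{ikjl} h_{kl}$, with the sign chosen such that $\Rm(g) = \Ric$.
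For every function $\phi$
\begin{align}
 \Box |\nabla \phi|^2 &= 2 \ip{\nabla \Box \phi}{\nabla \phi} - 2 |\nabla^2 \phi|^2 + 2(n-1) |\nabla \phi|^2, \label{eq:Bochner} \\
 \Box \nabla^2 \phi &= \nabla^2 \Box \phi + 2 \Rm(\nabla^2 \phi) + 2(n-1) \nabla^2 \phi. \label{eq:Hessian}
\end{align}
Moreover,
\begin{equation} \label{eq:evolE}
 \Box E = 2 \Rm(E), \qquad \Box \tr E = 2 |E|^2 - 2(n-1) \tr E, \qquad \DIV E = \tfrac12 \nabla \tr E.
\end{equation}

\subsection{Short-time estimates}
From here until the end of section \ref{sec:final} let $n = 3$.
Then $\tr E = R + 6$ and
\begin{equation} \label{eq:Rm3}
 \Rm(h) = h - (\tr h) g + E * h.
\end{equation}
At each point, $|E|$ and $\max |{\sec} + 1|$ agree up to a bounded factor.

\begin{Lemma} \label{Lem:short}
Let $(g_t)_{t \in [0,T]}$ be a flow with $|E| \leq \delta$.
\begin{enumerate}[(a)]
\item $\sup_M |E_t| \leq e^{C(1+\delta)(t-t')} \sup_M |E_{t'}|$ for $t' \leq t$.
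\item If $\delta \leq 1$, then $|\nabla^j E_t| \leq C_j \delta$ for $t \geq 1$ and all $j$.
\end{enumerate}
The constants $C$, $C_j$ are universal.
\end{Lemma}
\begin{proof}
Part (a) is the maximum principle for (\ref{eq:evolE}).
For (b), Shi's estimates \cite{Shi} bound all derivatives of the curvature for $t \geq \frac12$. We can therefore view (\ref{eq:evolE}) as a linear equation for $E$ and apply interior estimates on local covers.
\end{proof}

\subsection{The conjugate heat kernel} \label{subsec:chk}
Let $(g_t)_{t \in [0,t_0]}$ be a negatively curved flow on a simply connected manifold $M$ and let $x_0 \in M$.
Denote by $v = e^{-f}$ the fundamental solution of $-\partial_t v = \triangle v - (R+6) v$ based at $(x_0,t_0)$.
Then $d\nu_t = v \, d{\vol_{g_t}}$ is a probability measure, and
\begin{equation} \label{eq:f}
 \partial_t f = - \triangle f + |\nabla f|^2 - (R+6), \qquad \frac{d}{dt} \int \phi \, d\nu_t = \int \Box \phi \, d\nu_t.
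\end{equation}
On compact subintervals of $(0,t_0)$, the function $v$ has bounded derivatives, obeys a Gaussian upper bound and satisfies $|\nabla f|^2 \leq C(1+|f|)$, with constants depending on the subinterval and the flow (see \cite{CTY}).
The last bound gives $\sup_{B(x,1)} v \leq C_\theta v(x)^{1-\theta}$ for every $\theta > 0$. By interpolation, $|\nabla^j f| \leq C_{j,\theta} v^{-\theta}$ for all $j \geq 1$ and $\theta > 0$.
So every polynomial in the derivatives of $f$ with bounded coefficients is $\nu_t$-integrable, locally uniformly in $t$.
This justifies all integrations by parts and differentiations under the integral in section \ref{sec:mono}. The constants in this paragraph will not enter our estimates.

\section{Outline of the proof} \label{sec:Outline}
We have to show that a flow with $\delta = \sup |E| \ll 1$ satisfies $\delta \leq C \sup |E_0|$, no matter how long its time interval is.
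On $\IH^3$, the linearization of (\ref{eq:evolE}) has a spectral gap in $L^2$, but not in $L^\infty$, because of the cusp deformations which play the main role in \cite{Bam}.
So a perturbative argument only controls $E$ for a time of order $\delta^{-1}$.
Moreover, the solitons (\ref{eq:soliton}) show that no power of $|E|$ needs to be integrable in time.
We therefore need an estimate whose error terms vanish on these solitons exactly.

On the universal cover, we choose a time dependent Busemann function $r$. Its Hessian $A$ is the second fundamental form of the horospheres, and $H = \tr A$ is their mean curvature. The function
\begin{equation} \label{eq:defEE}
 \EE = |A|^2 - 2 - 4 \log (H/2)
\end{equation}
measures the squared distance of $A$ from the identity.
We will also define a quantity $\omega \geq 0$ which measures the deviation from the family (\ref{eq:soliton}) with $r = s$.
The point of (\ref{eq:defEE}) is that, up to divergences, $\Box \EE$ is \emph{quadratic} in the tensors which make up $\omega$. After a correction by a scalar curvature term, the resulting quadratic form is negative definite.

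Following Perelman \cite{Per1}, we integrate against the conjugate heat kernel $e^{-f}$.
The divergences then produce errors which involve $\nabla f - H \nabla r$. These are controlled by a second differential inequality, and the two inequalities combine to a monotonicity formula.
It implies that if $\sup |E_0| \ll \delta$, then $|E| \ll \delta$ on average in the distant past of every point.
A Liouville theorem for the linearized equation turns this into a pointwise bound, contrary to the definition of $\delta$.

In sections \ref{sec:horo}--\ref{sec:final}, the letters $c$, $C$ and the symbol $O(\cdot)$ refer to positive universal constants which may change from line to line. The number $\delta$ is assumed to be smaller than a universal constant, which is chosen last.

\section{Horospheres under Ricci flow} \label{sec:horo}
\subsection{Setting}
In this and the next section, $M$ is simply connected and $(g_t)_{t \in [0,t_0]}$, $t_0 \geq 2$, is a flow with $|E| \leq \delta$.
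So all time slices are Cartan-Hadamard manifolds. We only consider times $t \geq 1$.

Let $r$ be a time dependent function on an open set with $|\nabla r| = 1$. Set
\[ V = \nabla r, \qquad \Pi = g - V \otimes V, \qquad A = \nabla^2 r, \qquad H = \tr A, \qquad \sigma = A - \tfrac12 H \Pi, \]
and let $K$ be the Gauss curvature of the level sets of $r$.
A prime denotes $\nabla_V$, so $V' = 0$. The superscript $\top$ denotes the part of a tensor which is tangential to the level sets.
We write $D$ for the connection on the bundle $V^\perp$ obtained by projecting $\nabla$, and $D^\top$ for its restriction to tangential directions.
For tangential vector fields, $\DIV$ agrees with the divergence $\DIV^\top$ of the level sets.
Define furthermore
\[ u = \tfrac12 |A|^2 - 1, \qquad S = R + 6 - 2 |\sigma|^2, \qquad P = \Ric(V)^\top, \qquad Y = \tfrac12 \nabla^\top \Box r. \]
Note that $H^2 = 4 + 4u - 2|\sigma|^2$ and $\det A = 1 + u - |\sigma|^2$, where the determinant is taken on $V^\perp$.

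The equations of Riccati, Codazzi and Gauss read
\begin{equation} \label{eq:Ric}
\begin{gathered}
 E(V,V) = -H' - 2u, \qquad P = \DIV^\top \sigma - \tfrac12 \nabla^\top H, \\
 \Ric^\top = K \Pi - A' - HA.
\end{gathered}
\end{equation}
Taking the trace gives the first of the following identities. The second one is the variation formula for the Gauss curvature.
\begin{equation} \label{eq:K}
 K = H' + 3u + \tfrac12 S, \qquad K' + HK = \DIV P.
\end{equation}
Every function $\phi$ satisfies
\begin{equation} \label{eq:commute}
 \nabla^\top (\phi') = (\nabla^\top \phi)' + A \nabla^\top \phi.
\end{equation}
By (\ref{eq:Bochner}) we have $(\Box r)' = 2u$. Hence
\begin{equation} \label{eq:Y}
 \nabla \Box r = 2 u V + 2Y, \qquad Y' + AY = \nabla^\top u.
\end{equation}

\subsection{The Busemann function}
For a single metric, the Hessian estimate in the next Lemma goes back to \cite{HI}.

\begin{Lemma} \label{Lem:Busemann}
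There is a function $r$ on $M \times [1,t_0]$ with $|\nabla r| = 1$ such that all spatial derivatives of $r$ and $\partial_t r$ are continuous, and such that at each time:
\begin{enumerate}[(a)]
\item $|A - \Pi| \leq C \sup_M |E_t|$.
\item $|\nabla^j (A - \Pi)| + |\nabla^j Y| \leq C_j \delta$ for all $j \geq 0$.
\item There is a smooth tangential vector field $Z$ with $|\nabla^j Z| \leq C_j \delta$ and
\begin{equation} \label{eq:Z}
 Z' + (H - A) Z = P, \qquad K = \DIV Z.
\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
First let $r = d_t(\cdot, y)$ for a point $y$. This function is smooth in space and time away from $y$.
By Hessian comparison, $A \geq 0$, and $\widehat A = A - \Pi$ satisfies $|\widehat A| \leq C \sup_M |E_t| + C e^{-r}$ for $r \geq 1$.
Fix a universal $r_0$ such that $|\widehat A| \leq \frac1{10}$ for $r \geq r_0$.
By Lemma \ref{Lem:short}(b), all spatial derivatives of $r$ and $\partial_t r$ are universally bounded along $\{ r = r_0 \}$.

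Suppose that a tensor $T$ solves $T' + BT = F$, where $B$ is a field of endomorphisms whose symmetric part is $\geq \frac12$.
Then $|T|' \leq -\frac12 |T| + |F|$.
Moreover, $\nabla T$ solves an equation of the same type, in which $B$ is replaced by $1 \otimes B + A \otimes 1$ and $F$ by $\nabla F + (\nabla B + \Rm * V) * T$.
By (\ref{eq:Rm3}), the Riccati equation has the form
\[ \widehat A' + 2 \widehat A + \widehat A^2 = E * V * V, \]
so its derivative is an equation of this type for $\nabla \widehat A$.
The same is true for (\ref{eq:Y}), with $B = A + V \otimes V$.
By induction on $j$ we obtain
\[ |\nabla^j \widehat A| + |\nabla^j Y| \leq C_j (\delta + e^{-r/4}) \qquad \text{on } \{ r \geq r_0 \}. \]

Now fix $x_* \in M$, let $y_i \to \infty$ and set $r_i = d_t(\cdot, y_i) - d_t(x_*, y_i)$.
Since $\nabla \partial_t r_i = \nabla H_i + 2 u_i V_i + 2 Y_i$ and $\partial_t r_i (x_*, \cdot) = 0$, a subsequence converges with all spatial derivatives, locally uniformly in space-time, to a function $r$.
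Up to an error $O(e^{-L/2})$, the value of $Y_i$ is given by an integral of $\nabla^\top u_i$ along a geodesic segment of length $L$.
So $Y_i$, and hence $\partial_t r_i$, converges in the same sense. This proves (a) and (b).

The integral curves of $V$ are complete geodesics.
Integrating the first equation in (\ref{eq:Z}) from $r = -\infty$ gives a bounded tangential solution $Z$, whose derivatives are estimated as above.
This equation says that $[V,Z] + HZ = P$. Its divergence is $(\DIV Z)' + H \DIV Z = \DIV P$.
By (\ref{eq:K}), the bounded function $\phi = K - \DIV Z$ thus solves $\phi' + H \phi = 0$. Since $H \geq 1$, it vanishes.
\end{proof}

We fix $r$ and $Z$ from now on, and define $\omega \geq 0$ by
\[ \omega^2 = |DA|^2 + u^2 + |Y|^2 + |Z|^2 + S^2 + |\nabla S|^2. \]
Then $\omega \leq C \delta$. By (\ref{eq:Ric}), (\ref{eq:K}), (\ref{eq:Y}) and (\ref{eq:Z})
\begin{equation} \label{eq:Oomega}
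 K, \;\; E(V), \;\; \Ric^\top + HA, \;\; \nabla R, \;\; \nabla \partial_t r, \;\; Y', \;\; Z' \;\; = \;\; O(\omega).
\end{equation}
In contrast, $\sigma$ and $H - 2$ are only $O(\delta)$.

\subsection{Calculations}
\begin{Lemma} \label{Lem:evol}
The function $\EE$ from (\ref{eq:defEE}) satisfies $c |A - \Pi|^2 \leq \EE \leq C |A - \Pi|^2$ and
\begin{equation} \label{eq:evolEE}
 \Box \EE = - 2 |DA|^2 - 4 |\nabla \log H|^2 - 8u^2 + 8K(u - |\sigma|^2) + 4 \big\langle A - \tfrac2H \Pi, \nabla Y \big\rangle.
\end{equation}
Moreover,
\begin{equation} \label{eq:evolS}
 \Box S = -4S - 8 \ip{\sigma}{\nabla Y} + O(\delta \omega).
\end{equation}
\end{Lemma}
\begin{proof}
The first claim holds because $\EE = |\sigma|^2 + (H-2)^2 + O(|H-2|^3)$.
By (\ref{eq:Hessian}) and (\ref{eq:Y})
\begin{equation} \label{eq:evolA}
 \Box A = 2 \nabla (uV + Y) + 2 \Rm(A) + 4A.
\end{equation}
By (\ref{eq:Ric}) we have $\ip{\Ric}{A} = KH - u' - 2(1+u)H$. So the trace of (\ref{eq:evolA}) is
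\begin{equation} \label{eq:evolH}
 \Box H = 2(K-u) H + 2 \DIV Y.
\end{equation}
Next, we pair (\ref{eq:evolA}) with $A$ and use
\begin{gather*}
 |\nabla A|^2 = |DA|^2 + 2|A^2|^2 = |DA|^2 + 2 |A|^4 - 4 (\det A)^2, \\
 \ip{\Rm(A)}{A} = 2 (K - \det A) \det A.
\end{gather*}
The terms $(\det A)^2$ cancel, and $-4|A|^4 + 8|A|^2 = -8u|A|^2$. Hence
\begin{equation} \label{eq:evolA2}
 \Box |A|^2 = -2|DA|^2 - 4u|A|^2 + 8K \det A + 4 \ip{A}{\nabla Y}.
\end{equation}
Since $\Box \log H = H^{-1} \Box H + |\nabla \log H|^2$, equations (\ref{eq:evolH}) and (\ref{eq:evolA2}) imply (\ref{eq:evolEE}).
They also imply
\[ \Box |\sigma|^2 = -2 |D\sigma|^2 - 4(u+K)|\sigma|^2 + 4 \ip{\sigma}{\nabla Y} = 4 \ip{\sigma}{\nabla Y} + O(\delta\omega). \]
Finally, $E = 2\Pi - HA + O(\omega)$ and $|2\Pi - HA|^2 = 4|\sigma|^2 + 2u(H^2-4)$. So $|E|^2 = 4|\sigma|^2 + O(\delta\omega)$, and (\ref{eq:evolE}) gives $\Box R = -4S + O(\delta\omega)$. This proves (\ref{eq:evolS}).
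\end{proof}

For flows with a local $T^2$-symmetry, one has $K = 0$ and $Y = 0$ for the foliation by orbits, and (\ref{eq:evolA2}) reduces to an equation of the kind used by Lott and Sesum \cite{LS}.

\section{The monotonicity formula} \label{sec:mono}
\subsection{Introduction}
We keep the setting of the last section, and let $d\nu_t = e^{-f} d{\vol}$ be the conjugate heat kernel measure based at some point $(x_0,t_0)$. Our goal is

\begin{Proposition} \label{Prop:average}
If $|E_0| \leq \varepsilon$, then for $1 \leq t \leq t_0 - 1$
\[ \int_M |E_t|^2 \, d\nu_t \leq C \delta \big( \varepsilon + \delta^{3/2} + \delta (t_0 - t)^{-1/2} \big). \]
\end{Proposition}

All integrals in this section are taken over $M$ with respect to $\nu_t$, for $1 \leq t < t_0$.
Define a function $q$ and a tangential vector field $W$ by
\[ \nabla f = (H - q) V + W. \]
For functions $\phi$ and tangential vector fields $X$, integration by parts gives
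\begin{equation} \label{eq:ibp}
 \int \phi' = - \int q \phi, \qquad \int \DIV X = \int \ip{X}{W}.
\end{equation}
We will use the abbreviations
\[ \Omega = \int \omega^2, \qquad N = \int \big( |W|^2 + |W'|^2 + |W|^4 + q^4 \big). \]
It is important that $N$ does not contain $q^2$. Already on $\IH^3$, the integral of $q^2$ decays only like $(t_0-t)^{-1}$, which is not integrable in time.

\subsection{The estimate for the horospheres}
\begin{Lemma} \label{Lem:F}
There is a universal $\Lambda_1 \geq 1$ such that $F = \int (\EE + \Lambda_1 S^2)$ satisfies
\[ \frac{dF}{dt} \leq - c \, \Omega + C \delta^2 N. \]
\end{Lemma}
\begin{proof}
Set
\[ \Err = \int \big( (\delta + |q|) \omega^2 + \delta \omega |W| \big), \]
and write $\phi_1 \approx \phi_2$ if $| \int (\phi_1 - \phi_2) | \leq C \Err + C \int |S| \omega$.
By (\ref{eq:ibp}) we have the following two rules:
\[ \phi' \approx 0 \;\; \text{if } \phi = O(\omega^2), \qquad \DIV X \approx 0 \;\; \text{if $X = O(\delta\omega)$ is tangential.} \]
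Let $U = \nabla^\top u$. Up to errors $O(\delta\omega)$, we have
\begin{equation} \label{eq:linear}
 \nabla H = \nabla u, \qquad \DIV^\top \sigma = P + \tfrac12 U, \qquad U = Y' + Y, \qquad P = Z' + Z.
\end{equation}

\emph{Step 1: Reduction to a quadratic form.}
Since $K = \DIV Z$,
\[ K |\sigma|^2 = \DIV (|\sigma|^2 Z) + O(\delta \omega^2) \approx 0. \]
For a traceless symmetric tensor on a surface, the Bochner formula reads
\[ |D^\top \sigma|^2 = 2 |{\DIV^\top \sigma}|^2 - 2K|\sigma|^2 + \DIV^\top (\sigma * D^\top \sigma). \]
Therefore
\begin{equation} \label{eq:DA}
 2 |DA|^2 = 2 |D\sigma|^2 + |\nabla H|^2 \approx 2 |\sigma'|^2 + |2P + U|^2 + |U|^2 + (u')^2.
\end{equation}
We have $A - \frac2H \Pi = O(\delta)$ and $\DIV^\top (A - \frac2H \Pi) = P + \frac32 U + O(\delta\omega)$. So (\ref{eq:evolEE}) becomes
\begin{multline} \label{eq:step1}
 - \Box \EE \approx 2|\sigma'|^2 + 4|P|^2 + 4 \ip{P}{U} + 3|U|^2 + 4\ip{P}{Y} + 6 \ip{U}{Y} \\
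 + 2(u')^2 + 8u^2 - 8Ku.
\end{multline}

\emph{Step 2: Elimination of $u$ and $K$.}
The first equation in (\ref{eq:K}) and $u u' \approx 0$ give
\[ Ku \approx 3u^2, \qquad K u' \approx (u')^2. \]
On the other hand, $Ku = u \DIV Z \approx - \ip{Z}{U}$.
Multiplying the second equation in (\ref{eq:K}) by $u$ and using $(Ku)' \approx 0$, we get $-Ku' + 2Ku \approx -\ip{P}{U}$. Thus
\begin{equation} \label{eq:uu}
 3u^2 \approx - \ip{Z}{U}, \qquad (u')^2 - 6u^2 \approx \ip{P}{U}.
\end{equation}
So the second line of (\ref{eq:step1}) is $\approx 2(u')^2 - 16u^2 \approx 2 \ip{P}{U} + \frac43 \ip{Z}{U}$, and
\[ - \Box \EE - 2|\sigma'|^2 \approx 4|P|^2 + 6 \ip{P}{U} + 3|U|^2 + 4\ip{P}{Y} + 6 \ip{U}{Y} + \tfrac43 \ip{Z}{U}. \]

\emph{Step 3: Positivity.}
We insert the last two equations of (\ref{eq:linear}) and use
\[ \ip{Y'}{Y} \approx 0, \qquad \ip{Z'}{Z} \approx 0, \qquad \ip{Z}{Y'} \approx - \ip{Z'}{Y}. \]
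This gives
\begin{multline*}
 - \Box \EE - 2|\sigma'|^2 \approx 4|Z'|^2 + 6 \ip{Z'}{Y'} + 3 |Y'|^2 + \tfrac83 \ip{Z'}{Y} \\
 + 4|Z|^2 + \tfrac{34}3 \ip{Z}{Y} + 9 |Y|^2.
\end{multline*}
After adding $\frac83 \ip{Y'}{Y} \approx 0$, the right hand side equals
\[ Q = |Z'|^2 + 3 \big| Z' + Y' + \tfrac49 Y \big|^2 + 4 \big| Z + \tfrac{17}{12} Y \big|^2 + \tfrac{41}{108} |Y|^2, \]
which is a positive definite form in $(Y,Y',Z,Z')$.
By (\ref{eq:linear}), (\ref{eq:DA}) and (\ref{eq:uu}), there is another quadratic form $Q_1$ in the same variables, with constant coefficients, such that
\[ |DA|^2 + u^2 + |Y|^2 + |Z|^2 \approx |\sigma'|^2 + Q_1. \]
Since $Q_1 \leq CQ$, we conclude that
\[ \frac{d}{dt} \int \EE \leq - c \int \big( \omega^2 - S^2 - |\nabla S|^2 \big) + C \int |S| \omega + C \Err. \]

\emph{Step 4: The scalar curvature term.}
We have $S \ip{\sigma}{\nabla Y} = \DIV (S \sigma Y) + O(\delta \omega^2)$. So by (\ref{eq:evolS}) and (\ref{eq:ibp})
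\[ \frac{d}{dt} \int S^2 \leq - \int \big( 2|\nabla S|^2 + 8S^2 \big) + C \Err. \]
For a sufficiently large $\Lambda_1$, the last two inequalities and Young's inequality yield $dF/dt \leq - c\,\Omega + C \Err$.
Finally, since $\omega \leq C\delta$, we have for every $\eta > 0$
\[ |q| \omega^2 + \delta \omega |W| \leq \eta \omega^2 + C(\eta) \delta^2 (q^4 + |W|^2). \]
The Lemma follows by choosing $\eta$ and $\delta$ small.
\end{proof}

\subsection{The estimate for the heat kernel}
\begin{Lemma} \label{Lem:G}
There is a universal $\Lambda_2 \geq 1$ such that $G = \int (q^2 + \Lambda_2 |W|^2)$ satisfies
\[ \frac{dG}{dt} \geq c N - C \Omega. \]
\end{Lemma}
\begin{proof}
Set $w = f' = H - q$ and $J = \int ( |D^\top W|^2 + |W' + W|^2 )$.

\emph{Step 1: Inequalities at a fixed time.}
By (\ref{eq:ibp}), $\int q^4 = -3 \int q^2 q'$ and $\int |W|^4 = \int \DIV (|W|^2 W)$. The Cauchy-Schwarz inequality gives
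\begin{equation} \label{eq:fourth}
 \int q^4 \leq 9 \int |\nabla q|^2, \qquad \int |W|^4 \leq CJ.
\end{equation}
Again by (\ref{eq:ibp}),
\[ \int \big( |W'|^2 + |W|^2 \big) = \int \big( |W'+W|^2 + q |W|^2 \big) \leq J + \tfrac12 \int |W|^2 + \tfrac12 \int q^2 |W|^2. \]
Hence for every $\eta > 0$
\begin{equation} \label{eq:Wsquare}
 \int \big( |W'|^2 + |W|^2 + |W|^4 \big) \leq C(\eta) J + \eta \int q^4.
\end{equation}

\emph{Step 2: The evolution of $q$.}
If we view $\nu$ as a volume form, then $\partial_t \nu = \mathcal{L}_{\nabla f} \nu$ and $\mathcal{L}_V \nu = q \nu$.
Applying $\partial_t - \mathcal{L}_{\nabla f}$ to the second equation gives
\[ \big( \partial_t q - \ip{\nabla f}{\nabla q} \big) \nu = \mathcal{L}_X \nu, \qquad X = \partial_t V - [\nabla f, V]. \]
By (\ref{eq:Oomega}), the vector field $V$ satisfies $\partial_t V = \nabla \partial_t r + 2 E(V) = O(\omega)$.
Moreover, $\nabla_{\nabla f} V = AW$ and $\nabla_V \nabla f = \nabla w - AW$.
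So $X = - \nabla q - 2AW + O(\omega)$ and
\[ \frac{d}{dt} \int q^2 = -2 \int \ip{\nabla q}{X} \geq \int |\nabla q|^2 - C \int |W|^2 - C \Omega. \]
Using (\ref{eq:fourth}), and (\ref{eq:Wsquare}) with a small universal $\eta$, we find a universal $\Lambda_2 \geq 1$ such that
\begin{equation} \label{eq:evolq}
 \frac{d}{dt} \int q^2 \geq \tfrac1{18} N - \Lambda_2 J - C \Omega.
\end{equation}

\emph{Step 3: The evolution of $W$.}
Let $\Box^+ = \nabla_t + \triangle - 2 \nabla_{\nabla f}$. For functions, $\int \Box^+ \phi = \int \Box \phi$.
Recall that $\nabla_t \nabla \phi = \nabla \partial_t \phi + E(\nabla \phi)$ and $\triangle \nabla \phi = \nabla \triangle \phi + \Ric (\nabla \phi)$.
Together with (\ref{eq:f}), this gives
\begin{align*}
 \Box^+ \nabla f &= 2 \Ric(\nabla f) + 2 \nabla f - \nabla R, \\
 \Box^+ V &= \nabla \partial_t r + E(V) + \nabla H + \Ric(V) - 2AW.
\end{align*}
Hence by (\ref{eq:Oomega})
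\[ (\Box^+ \nabla f)^\top = 2W - 2HAW + O(\omega)(1 + |\nabla f|), \qquad (\Box^+ V)^\top = -2AW + O(\omega). \]
We have $(\Box^+ (wV))^\top = w (\Box^+ V)^\top + 2A \nabla^\top w$, and $\nabla^\top w = W' + AW$ by (\ref{eq:commute}).
Since $W = \nabla f - wV$, it follows that
\[ (\Box^+ W)^\top = 2W - 2A^2 W - 2qAW - 2AW' + O(\omega)(1 + |q| + |W|). \]
Now we use $|\nabla W|^2 = |DW|^2 + |AW|^2$ and $A = \Pi + O(\delta)$ to obtain
\begin{multline*}
 \Box^+ |W|^2 \geq 2 |DW|^2 + 2|W|^2 - 4q|W|^2 - 2 (|W|^2)' \\
 - C \delta |W| \big( |W| + |q| |W| + |W'| \big) - C \omega |W| \big( 1 + |q| + |W| \big).
\end{multline*}
By (\ref{eq:ibp}), the integral of $-4q|W|^2$ equals that of $4 (|W|^2)'$. So the first four terms on the right integrate to $2J$, and
\begin{equation} \label{eq:evolW}
 \frac{d}{dt} \int |W|^2 \geq 2J - C \delta N - C \Omega^{1/2} N^{1/2}.
\end{equation}
The Lemma follows by adding $\Lambda_2$ times (\ref{eq:evolW}) to (\ref{eq:evolq}).
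\end{proof}

\subsection{Combining both estimates}
\begin{proof}[Proof of Proposition \ref{Prop:average}]
By Lemmas \ref{Lem:F} and \ref{Lem:G} there is a universal $\Lambda_3 > 0$ such that, for small $\delta$,
\begin{equation} \label{eq:monotone}
 \frac{d}{dt} \big( F - \Lambda_3 \delta^2 G \big) \leq - (c - C \delta^2) \Omega \leq 0.
\end{equation}
Since $N \geq cG^2$ and $\Omega \leq C\delta^2$, Lemma \ref{Lem:G} also gives $dG/dt \geq c G^2 - C \delta^2$.
If $c G^2 > 2C\delta^2$ at some time $t$, then $dG/dt \geq \frac{c}2 G^2$ from that time on. But $G$ is finite on $[t,t_0)$. So in any case
\[ G(t) \leq C \delta + C (t_0 - t)^{-1}. \]
By Lemmas \ref{Lem:short}(a) and \ref{Lem:Busemann}(a) we have $F(1) \leq C \varepsilon^2$. As $G(1) \geq 0$, (\ref{eq:monotone}) implies
\begin{equation} \label{eq:Fbound}
 F(t) \leq C \varepsilon^2 + C \delta^3 + C \delta^2 (t_0-t)^{-1}.
\end{equation}

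It remains to pass from $F$ to $E$. Let $\widehat A = A - \Pi$ and $t \leq t_0 - 1$. Then $\int |\nabla f|^2 \leq C + CG \leq C$, so by Lemma \ref{Lem:Busemann}(b)
\[ \int |\nabla \widehat A|^2 = - \int \big\langle \widehat A, \triangle \widehat A - \nabla_{\nabla f} \widehat A \big\rangle \leq C \delta F^{1/2}. \]
By (\ref{eq:Ric}) and (\ref{eq:K}), $|E| \leq C (|\widehat A| + |\nabla \widehat A| + |S|)$.
Since $F \leq C \delta^2$, we get $\int |E|^2 \leq C \delta F^{1/2}$, and the claim follows from (\ref{eq:Fbound}).
\end{proof}

\section{Long-time existence and convergence} \label{sec:final}
\subsection{A Liouville theorem}
Let
\[ \Phi_\tau(z,y) = (4\pi\tau)^{-3/2} \frac{d}{\sinh d} \exp \Big( - \tau - \frac{d^2}{4\tau} \Big), \qquad d = d(z,y), \]
be the scalar heat kernel of $\IH^3$.
In the next proof we reduce a tensor equation to a scalar one for a radial component, a device which is familiar from linearized gravity.

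\begin{Lemma} \label{Lem:Liouville}
Let $(h_t)_{t \leq 0}$ be a smooth and uniformly bounded family of symmetric $2$-tensors on $\IH^3$ with
\[ \partial_t h = \triangle h + 2h - 2 (\tr h) g, \qquad \DIV h = \tfrac12 \nabla \tr h. \]
Assume that for all $z \in \IH^3$ and $t \leq 0$
\begin{equation} \label{eq:avzero}
 \int_{\IH^3} |h_{t-\tau}|(y) \, \Phi_\tau(z,y) \, dy \longrightarrow 0 \qquad \text{as } \tau \to \infty.
\end{equation}
Then $h = 0$.
\end{Lemma}
\begin{proof}
The trace is a bounded ancient solution of $\Box \tr h = -4 \tr h$. So $\tr h = 0$ and $\DIV h = 0$.
Choose coordinates in which $g = ds^2 + e^{2s}(dx_1^2 + dx_2^2)$, and take components with respect to the frame $e_0 = \partial_s$, $e_i = e^{-s} \partial_i$.
The function $\phi = e^s$ satisfies $\nabla^2 \phi = \phi g$. Hence for $\eta = h(\nabla \phi, \nabla \phi) = e^{2s} h_{00}$ we have
\[ \triangle \eta = (\triangle h + 2h)(\nabla \phi, \nabla \phi) + 4 \phi (\DIV h)(\nabla \phi) + 2 \phi^2 \tr h = \partial_t \eta. \]
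With summation over $i,j \in \{ 1,2 \}$, the equation $\DIV h = 0$ reads
\[ (\partial_s + 1) \eta = - \partial_j (e^s h_{0j}), \qquad (\partial_s + 2)(e^s h_{0j}) = - \partial_i h_{ij}. \]
Let $\psi \in C_0^\infty(\IR^2)$ and denote convolution in $x$ by $\star$. Integrating both equations from $s = -\infty$ gives
\begin{equation} \label{eq:etarep}
 (\eta \star \psi)(s,x,t) = \int_0^\infty (e^{-a} - e^{-2a}) \, (h_{ij} \star \partial_i \partial_j \psi)(s-a,x,t) \, da.
\end{equation}
Translations in $x$ are isometries. So $\eta \star \psi$ is a \emph{bounded} solution of the heat equation, and for all $\tau > 0$
\begin{equation} \label{eq:etaheat}
 (\eta \star \psi)(z,t) = \int_{\IH^3} (\eta \star \psi)(y,t-\tau) \, \Phi_\tau(z,y) \, dy.
\end{equation}

We claim that (\ref{eq:avzero}) remains true if $|h|$ is composed with a fixed map $(s,x) \mapsto (s-a,x-x')$.
The translation in $x$ only changes the point $z$.
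The shift in $s$ has constant Jacobian and moves points by the distance $a$.
Since $|\nabla \log \Phi_\tau| \leq 1 + \frac{d}{2\tau}$, it changes $\Phi_\tau(z,\cdot)$ by a factor which is bounded independently of $\tau \geq 1$ on $\{ d \leq 3\tau \}$.
The integral of $\Phi_\tau(z,\cdot)$ over $\{ d > 3\tau \}$ tends to $0$. This proves the claim.

Now insert (\ref{eq:etarep}) into (\ref{eq:etaheat}) and let $\tau \to \infty$. By dominated convergence, $\eta \star \psi = 0$.
Since $\psi$ was arbitrary, $h(e_0,e_0) = 0$.
Every unit tangent vector is equal to $e_0$ for some choice of coordinates, so $h = 0$.
\end{proof}

\subsection{The a priori estimate}
\begin{Proposition} \label{Prop:apriori}
There are universal constants $\delta_0 > 0$ and $C_1 < \infty$ such that every $3$-dimensional flow $(g_t)_{t \in [0,T]}$ with $|E| \leq \delta_0$ satisfies
\[ \sup_{M \times [0,T]} |E| \leq C_1 \sup_M |E_0|. \]
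\end{Proposition}
\begin{proof}
Otherwise there is a sequence of flows $(M^i, g^i_t)$ for which $\delta_i = \sup |E^i| > 0$ and $\varepsilon_i = \sup |E^i_0|$ satisfy $\delta_i \to 0$ and $\varepsilon_i / \delta_i \to 0$.
We may assume that the $M^i$ are simply connected.
Choose points $(x_i,t_i)$ at which $|E^i| \geq \frac12 \delta_i$. By Lemma \ref{Lem:short}(a), $t_i \to \infty$.

The injectivity radii are infinite. So by Lemma \ref{Lem:short}(b), a subsequence of the pointed flows $(M^i, (g^i_{t_i + t})_{t \leq 0}, x_i)$ converges smoothly to the constant flow on $\IH^3$, and $\delta_i^{-1} E^i_{t_i+t}$ converges smoothly to a family $(h_t)_{t \leq 0}$ with $|h| \leq 1$ and $h_0 \neq 0$.
By (\ref{eq:evolE}) and (\ref{eq:Rm3}), $h$ solves the equations in Lemma \ref{Lem:Liouville}.

Let $z \in \IH^3$ and $t \leq 0$, and choose $z_i \in M^i$ converging to $z$.
The conjugate heat kernels based at $(z_i, t_i + t)$ converge locally to the heat kernel of $\IH^3$.
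By Proposition \ref{Prop:average} and Fatou's Lemma,
\[ \int_{\IH^3} |h_{t-\tau}|^2(y) \, \Phi_\tau(z,y) \, dy \leq C \tau^{-1/2} \qquad \text{for all } \tau \geq 1. \]
This implies (\ref{eq:avzero}). So $h = 0$, a contradiction.
\end{proof}

\subsection{The final argument}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
Consider the maximal flow starting from $g_0$.
By Lemma \ref{Lem:short}(a), $\sup_{M \times [0,T]} |E|$ is continuous in $T$.
If $\varepsilon_0$ is small, then by Proposition \ref{Prop:apriori} this supremum never reaches $\delta_0$, and is therefore at most $C\varepsilon$.
So the flow exists for all time and satisfies the asserted pinching.

Assume now that $E_0 \in L^2$. Since $\Box |E|^2 \leq C|E|^2$, comparison with the heat equation shows that $\Vert E_t \Vert_{L^2}$ is bounded on compact time intervals.
For compactly supported symmetric $2$-tensors, Koiso's Weitzenb\"ock formula (\cite{Koi}, see also \cite[subsection 2.3]{Bam}) and (\ref{eq:Rm3}) give
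\[ \int_M |\nabla h|^2 \, d{\vol} \geq \int_M \big( (3 - C\varepsilon) |h|^2 - (\tr h)^2 \big) \, d{\vol}. \]
We apply this to $h = \chi E$, where $\chi$ is a time independent cutoff function. By (\ref{eq:evolE}) and (\ref{eq:Rm3})
\[ \frac{d}{dt} \int_M \chi^2 |E|^2 \, d{\vol} \leq - (2 - C \varepsilon) \int_M \chi^2 |E|^2 \, d{\vol} + 2 \int_M |\nabla \chi|^2 |E|^2 \, d{\vol}. \]
Letting $\chi \to 1$, we obtain $\Vert E_t \Vert_{L^2}^2 \leq e^{-t} \Vert E_0 \Vert_{L^2}^2$.

Let $\mu_t(x)$ be the volume of the unit ball around $x$ with respect to $g_t$.
For $t \geq 1$ we have $|E|, |\nabla E| \leq 1$. So if $|E_t|(x) = \lambda$, then $|E_t| \geq \lambda/2$ on $B_t(x,\lambda/2)$, and the Bishop-Gromov inequality yields
\begin{equation} \label{eq:pointwise}
 |E_t|^5(x) \leq C e^{-t} \Vert E_0 \Vert_{L^2}^2 \, \mu_t(x)^{-1}.
\end{equation}
The same inequality and $|\dot g| \leq C\varepsilon$ give
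\begin{equation} \label{eq:mu}
 \mu_t(x) \geq c \, e^{-C\varepsilon |t-t'|} \mu_{t'}(x), \qquad \mu_t(x) \geq c \, e^{-C d_t(x,y)} \mu_t(y).
\end{equation}
So if $\varepsilon_0$ is small, then on every compact subset $|E_t|$ is bounded by a multiple of $e^{-t/10}$.
By interpolation with Lemma \ref{Lem:short}(b), all derivatives of $E_t$ decay exponentially on compact subsets as well.
As in \cite{Ham}, it follows that $g_t$ converges smoothly and exponentially fast on compact subsets to a metric $g_\infty$ with $E = 0$. This metric is hyperbolic.

To see that $g_\infty$ is complete, fix $x_0 \in M$ and a small universal $\kappa > 0$.
By (\ref{eq:pointwise}) and (\ref{eq:mu}), there is a constant $C'$ which does not depend on $T \geq 1$ such that $|E_t| \leq C' e^{-t/10}$ on $B_T(x_0, \kappa T)$ for all $t \geq T$.
So for large $T$ we have $g_\infty \geq \frac14 g_T$ on this relatively compact ball.
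It therefore contains the $g_\infty$-ball of radius $\kappa T/2$ around $x_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
(a) On a closed manifold, the flow depends continuously on $g_0$ on finite time intervals, and the decay estimates above are locally uniform in $g_0$.
So the flow defines a continuous map $\Met_\varepsilon(M) \times [0,\infty] \to \Met_{C_0 \varepsilon}(M)$.
At $t = \infty$ it takes values in the space of hyperbolic metrics on $M$, which is contractible by Gabai's theorem \cite{Gab}.

(b) Apply the short-time existence and uniqueness result for modified Ricci deTurck flow \cite[subsections 2.2, 2.6]{Bam} to the lift of $g_0$ to $\IH^3$.
The solution descends to $M$. We obtain a universal $\tau > 0$ and a rescaled Ricci flow $(g_t)_{t \in [0,\tau]}$ such that, up to a diffeomorphism, $g_\tau$ is $C\varepsilon_1$-close to $\ov g$ in $C^2$.
So Theorem \ref{Thm:main} applies to $g_\tau$.
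By (\ref{eq:evolE}) we have $R + 6 \geq -Ce^{-4t}$ for $t \geq \tau$, so the volume stays bounded and the limit has finite volume.
It is isometric to $\ov g$ by Mostow-Prasad rigidity.
\end{proof}

\section{Higher dimensions} \label{sec:high}
\subsection{The initial metrics}
We will shrink the fibers of a Hopf fibration slowly in the radial direction.
That slow changes of the metrics on distance spheres preserve pinching is an idea from \cite{FJ}.
Our choice of spheres is suggested by Pedersen's Einstein metrics on the $4$-ball \cite{Ped}. Ricci flows on $\IR^4$ with the same symmetry were studied in \cite{DG}.
In this section, constants may depend on $n$.

Let $k \in \{ 1, 3 \}$ with $l = n - 2k - 2 \geq 0$, and set $m = n-1$.
Split the round metric on $S^{2k+1}$ as $g^h + g^v$ according to the Hopf fibration with fiber $S^k$.
On $\IR^n = \IR^{2k+2} \times \IH^l$, with radial coordinate $s$ on the first factor, consider
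\[ g^\rho = g_B + \sinh^2 s \, (g^h + e^{-2\rho} g^v), \qquad g_B = ds^2 + \cosh^2 s \, g_{\IH^l}, \]
where $\rho$ is a function on the half space $B = [0,\infty) \times \IH^l$ of $\IH^{l+1}$. For $\rho = 0$ this is the hyperbolic metric.

Let $\eta > 0$ be small and assume that
\begin{equation} \label{eq:rho}
 0 \leq \rho \leq \tfrac12 s, \qquad \rho = 0 \text{ on } \{ s \leq \eta^{-1} \}, \qquad |\nabla \rho| + |\nabla^2 \rho| \leq C \eta.
\end{equation}
Then $g^\rho$ is complete and $|{\sec} + 1| = O(\eta)$.
To see the latter, set $b = \sinh s$ and $c = e^{-\rho} b$.
On $\{ s \geq \eta^{-1} \}$, the gradients of $\log b$ and $\log c$ equal $\nabla s + O(\eta)$, and the Hessians on $B$ satisfy $b^{-1} \nabla^2 b, \, c^{-1} \nabla^2 c = g_B + O(\eta)$.
The spheres have intrinsic curvature $O(c^{-2})$, and the intrinsic covariant derivative of their horizontal projection is $O(c^{-1})$.
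Since $c^{-1} = O(\eta)$ and the copies of $B$ are totally geodesic, the equations of Gauss, Codazzi and Riccati give the claim.

From now on let $\rho = \rho_*(\eta s)$, where $\rho_* \geq 0$ is a fixed smooth function which vanishes on $[0,1]$ and has slope $1$ on $[2,\infty)$. It satisfies (\ref{eq:rho}).

\subsection{The invariant flow}
\begin{Proposition} \label{Prop:invariant}
Let $(g_t)_{t \in [0,T)}$ be the maximal flow starting from $g^\rho$.
If $k = 1$, then its curvature is unbounded on $\IR^n \times [0,T)$. If $k = 3$, then $T < \infty$.
\end{Proposition}
\begin{proof}
Assume that $T = \infty$ and, if $k = 1$, that $|{\sec}| \leq \Lambda$ at all times. Below, constants may depend on $\Lambda$, but not on $t$.

The flow is invariant under $\Isom \IH^l$ and under all isometries of $S^{2k+1}$ which preserve the Hopf fibration. So
\[ g_t = ds^2 + b^2 g^h + c^2 g^v + a^2 g_{\IH^l}, \]
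where $s$ now denotes the $g_t$-distance from the axis $\{ 0 \} \times \IH^l$, and $a,b,c$ depend on $s$ and $t$.
The functions $b/s$ and $c/s$ are smooth on $\IR^n$ and equal to $1$ on the axis.
The horizontal and vertical Ricci curvatures of the spheres are
\[ F_h = \frac{4k}{b^2} - \frac{2k c^2}{b^4}, \qquad F_v = \frac{k-1}{c^2} + \frac{(k+1)c^2}{b^4}, \]
and those of $g_t$ are $F_h - \triangle \log b$ and $F_v - \triangle \log c$. Hence
\begin{equation} \label{eq:bc}
 \Box \log b = -m - F_h, \qquad \Box \log c = -m - F_v.
\end{equation}
Where $c \geq b$, we have $F_h \leq F_v$. So $c \leq b$ at all times by the maximum principle, and $2k \leq b^2 F_h \leq 4k$.

\emph{Step 1: There is a constant $L \geq 1$ such that $b_s^2 \leq L(1+b^2)$ at all times.}
If $k = 1$, then this holds because the horizontal plane has curvature
\begin{equation} \label{eq:Khor}
 b^{-2} \big( 4 - 3c^2/b^2 - b_s^2 \big).
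\end{equation}
If $k = 3$, set $\beta = \log b$, $\gamma = \log c$ and $p = \beta_s^2$.
We have $|\nabla^2 \beta|^2 \geq 4p^2 + 3 \beta_s^2 \gamma_s^2$ and $-2 \beta_s (F_h)_s \leq 48 p b^{-2} + 24 |\beta_s \gamma_s| b^{-2}$.
So by (\ref{eq:Bochner}) and (\ref{eq:bc})
\[ \Box p \leq -8p^2 + 2mp + 48 p b^{-2} + 24 b^{-4}, \qquad \Box b^{-2} \geq -4 p b^{-2}. \]
The function $Q = p - 20 b^{-2}$ therefore satisfies
\[ \Box Q \leq p(2m - 8Q) - 32 p b^{-2} + 24 b^{-4}, \]
which is negative where $Q \geq m/4$.
Initially $Q \leq 1$.
On compact time intervals $b_{ss}/b$ is bounded, so $Q$ is bounded from above and negative near the axis.
Thus $Q \leq m/4$ at all times.

\emph{Step 2: A supersolution.}
Let $\theta = 1/(2L)$ and $\phi = (1+b^2)^{-\theta}$.
By (\ref{eq:bc}), $-\Box b^2 \geq 4(1+b^2) + 4b_s^2$. Hence
\[ \Box \phi = \theta \phi \Big( \frac{-\Box b^2}{1+b^2} - (1+\theta) \frac{4b^2 b_s^2}{(1+b^2)^2} \Big) \geq \theta (4 - 4 \theta L) \phi = 2 \theta \phi. \]

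\emph{Step 3: The function
\[ z = \log \frac{c}{b} \quad (k = 1), \qquad z = \frac12 \log \frac{c^2 + 2/m}{b^2 + 1} \quad (k = 3) \]
satisfies $\Box z \leq C_2 (1+b^2)^{-1} \leq C_2 \phi$ for some constant $C_2$.}
If $k = 1$, then $\Box z = 4(b^2 - c^2)/b^4$.
By the curvature bound, there is an $s_0 > 0$ such that $b, c = s + O(s^3)$ and $b \geq s/2$ for $s \leq s_0$, uniformly in $t$.
By (\ref{eq:Khor}), we have $b^2 \geq \Lambda^{-1}$ at every critical point of $b$. Since $b \to \infty$ as $s \to \infty$, it follows that $b$ has a uniform positive lower bound on $\{ s \geq s_0 \}$. This proves the claim for $k = 1$.

If $k = 3$, then $c^2 F_v \geq 2$. As $\frac12 \log (c^2 + 2/m)$ is an increasing convex function of $\log c$, we get
\[ \Box \tfrac12 \log (c^2 + 2/m) \leq - \frac{c^2 (m + F_v)}{c^2 + 2/m} \leq -m. \]
On the other hand, by Step 1
\[ \Box \tfrac12 \log (b^2+1) = - \frac{b^2 (m + F_h)}{1+b^2} - \frac{2 b_s^2}{(1+b^2)^2} \geq -m - \frac{12 + 2L}{1+b^2}. \]

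\emph{Step 4: The contradiction.}
We have $z \leq 0$ at all times, and at time $0$ we have $z \to -\infty$ as $s \to \infty$.
So for every $j > 0$ there is a constant $L_j > 0$ with $z \leq -j + L_j \phi$ at time $0$.
By Steps 2 and 3 and the maximum principle,
\[ z \leq -j + \frac{C_2}{2\theta} \phi + L_j e^{-2\theta t} \phi \]
at all times.
On the axis, $\phi = 1$ and $z$ is a constant which does not depend on $t$.
Letting first $t \to \infty$ and then $j \to \infty$ gives a contradiction.
\end{proof}

\subsection{Closed examples}
\begin{proof}[Proof of Theorem \ref{Thm:high}]
Part (b) is the case $k = 3$ of Proposition \ref{Prop:invariant}, for small $\eta$.

For (a), let $k = 1$. Let $d$ be the distance in $B$ from a point of $\{ s = 0 \}$, and let $\chi : [0,\infty) \to [0,1]$ be a smooth function which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$.
Since $\rho \leq C \eta d$, the functions $\rho_j = \chi(d/j) \rho$, $j \geq 1$, satisfy (\ref{eq:rho}) with a constant which does not depend on $j$.
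So for small $\eta$, all metrics $g^{\rho_j}$ have $|{\sec} + 1| \leq \varepsilon$.
Each of them agrees with the hyperbolic metric outside a ball.
By residual finiteness, the given closed hyperbolic manifold has a finite cover $M_j$ which contains an isometric copy of a slightly larger ball. On this copy we replace the hyperbolic metric by $g^{\rho_j}$.

Suppose that for all $j$ the resulting flow on $M_j$ has $\sec \leq \Lambda$ as long as it exists.
By (\ref{eq:evolE}), the scalar curvature is bounded from below, uniformly in $j$ and $t$. Hence the full curvature tensor is uniformly bounded, and the flows exist for all time.
Their initial metrics agree with $g^\rho$ on a sequence of sets which exhausts $\IR^n$.
By Shi's local estimates, a subsequence converges to a flow on $\IR^n \times [0,\infty)$ with uniformly bounded curvature and initial metric $g^\rho$.
By uniqueness, this contradicts Proposition \ref{Prop:invariant}.
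\end{proof}

\begin{thebibliography}{Bam3}

\bibitem[Bam1]{Bam} R. H. Bamler, \emph{Stability of hyperbolic manifolds with cusps under Ricci flow}, Adv. Math. 263 (2014); arXiv:1004.2058.

\bibitem[Bam2]{BamSym} R. H. Bamler, \emph{Stability of symmetric spaces of noncompact type under Ricci flow}, Geom. Funct. Anal. 25 (2015).

\bibitem[Bam3]{BamLT} R. H. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: Introduction}, Geom. Topol. 22 (2018).

\bibitem[CTY]{CTY} A. Chau, L.-F. Tam, C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem[CZ]{CZ} B.-L. Chen, X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[DG]{DG} F. Di Giovanni, \emph{Ricci flow of warped Berger metrics on $\IR^4$}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[FJ]{FJ} F. T. Farrell, L. E. Jones, \emph{Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989).

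\bibitem[FO]{FO} F. T. Farrell, P. Ontaneda, \emph{A caveat on the convergence of the Ricci flow for pinched negatively curved manifolds}, Asian J. Math. 9 (2005); arXiv:math/0311176.

\bibitem[Gab]{Gab} D. Gabai, \emph{The Smale conjecture for hyperbolic 3-manifolds: $\Isom(M^3) \simeq \mathrm{Diff}(M^3)$}, J. Differential Geom. 58 (2001).

\bibitem[Ham]{Ham} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).

\bibitem[HI]{HI} E. Heintze, H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977).

\bibitem[HJ]{HJ} U. Hamenst\"adt, F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, arXiv:2206.10438.

\bibitem[Koi]{Koi} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem[Lau]{Lau} J. Lauret, \emph{Ricci soliton solvmanifolds}, J. Reine Angew. Math. 650 (2011).

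\bibitem[LS]{LS} J. Lott, N. Sesum, \emph{Ricci flow on three-dimensional manifolds with symmetry}, Comment. Math. Helv. 89 (2014); arXiv:1102.4384.

\bibitem[MO]{MO} M. Min-Oo, \emph{Almost Einstein manifolds of negative Ricci curvature}, J. Differential Geom. 32 (1990).

\bibitem[Ped]{Ped} H. Pedersen, \emph{Einstein metrics, spinning top motions and monopoles}, Math. Ann. 274 (1986).

\bibitem[Per1]{Per1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per2]{Per2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[Shi]{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem[SSS]{SSS} O. Schn\"urer, F. Schulze, M. Simon, \emph{Stability of hyperbolic space under Ricci flow}, Comm. Anal. Geom. 19 (2011).

\bibitem[Ye]{Ye} R. Ye, \emph{Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. 338 (1993).

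\end{thebibliography}

\end{document}
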